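\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{conja}[thma]{Conjecture}
\newtheorem{cora}[thma]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{set}[lemma]{Setup}
\newtheorem{notn}[lemma]{Notation}
\newtheorem{rec}[lemma]{Recall}
\newtheorem{rem}[lemma]{Remark}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ht}{ht}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\rad}{rad}
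\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\dlog}{dlog}
\newcommand{\F}{\mathbb F}\newcommand{\E}{\mathbb E}\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}\newcommand{\HH}{\mathrm H}\newcommand{\Ca}{\mathcal C}
\newcommand{\LL}{\mathscr L}\newcommand{\NN}{\mathscr N}\newcommand{\VV}{\mathscr V}
\newcommand{\WW}{\mathcal W}\newcommand{\OO}{\mathcal O}
\newcommand{\bb}{\mathfrak b}\newcommand{\mm}{\mathfrak m}
\newcommand{\bt}{\mathbf t}\newcommand{\eps}{\varepsilon}

\title{The Second Moment of 2-Selmer Groups of Elliptic Curves in Characteristic 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be any global function field of characteristic $2$, and order the elliptic curves $E/K$ by height. We prove that $\#\Sel_2(E)$ has average $3$ and second moment $15$, as Poonen and Rains predicted, with a power-saving error term. The constant field is fixed and may be $\F_2$. Each of the $2$-Selmer ranks $0,1,2,3$ is shown to occur for a positive proportion of curves. The proof writes $\#\Sel_2(E)$ in terms of coefficients of Artin $L$-functions evaluated at the discriminant of $E$.
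\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{\bf Introduction}

Poonen and Rains modelled the Selmer group of an elliptic curve as an intersection of two random maximal isotropic subspaces. At the prime $2$, their prediction is the following.

\begin{conja}[{\cite[Conjecture 1.1]{PR}}]\label{conj}
Order the elliptic curves over a global field by height. The proportion with $\dim\Sel_2(E)=j$ is $\prod_{i\ge0}(1+2^{-i})^{-1}\prod_{i=1}^j2/(2^i-1)$, and the average of $(\#\Sel_2(E))^r$ is $C_r:=\prod_{i=1}^r(2^i+1)$.
\end{conja}

In characteristic $2$, Achenjang \cite{Ach} bounded the first of these moments from above. In this paper we determine the first two.

\begin{set}\label{set:main}
Let $k=\F_q$ with $q$ even. Let $B/k$ be a smooth, projective, geometrically connected curve of genus $g$, and let $K=k(B)$. The height of an elliptic curve $E/K$ is the degree of its Hodge bundle. We write $\Av_d(F)$ for the mean of a function $F$ over all $E/K$ of height at most $d$, each weighted by $1/\#\Aut(E)$.
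\end{set}

\begin{thma}\label{thm:main}
With notation as in Setup \ref{set:main}, there is a $\delta=\delta(K)>0$ such that
\[\Av_d(\#\Sel_2)=3+O(q^{-\delta d})\qquad\text{and}\qquad\Av_d\big((\#\Sel_2)^2\big)=15+O(q^{-\delta d}).\]
\end{thma}

The same argument also separates the first moment by parity.

\begin{thma}\label{thm:parity}
For $r=0$ and $r=1$, we have $\Av_d\big((-1)^{\dim\Sel_2}(\#\Sel_2)^r\big)=O(q^{-\delta d})$.
\end{thma}

\begin{cora}\label{cor}
The elliptic curves $E/K$ with $\dim\Sel_2(E)=0,1,2,3$ have lower densities at least
\[\frac16,\qquad\frac5{12},\qquad\frac{19}{72},\qquad\frac{19}{288},\]
respectively.
\end{cora}

To three places these bounds are $0.167$, $0.417$, $0.264$, $0.066$, and the conjectured densities are $0.210$, $0.419$, $0.280$, $0.080$. So for large $d$, the distribution of $\dim\Sel_2$ is within $0.09$ of the conjectured one in total variation.

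\begin{rem}
We do not prove all of Conjecture \ref{conj}. Our basic error term for the $r$th moment is about $q^{(r-5/2)d}$, which does not reach $r=3$. The method is also specific to characteristic $2$.
\end{rem}

\subsubsection*{\bf Prior Work}
Averages of Selmer groups over all elliptic curves were first bounded by de Jong \cite{dJ}. Bhargava and Shankar \cite{BS} showed that $\#\Sel_2$ has average $3$ over $\mathbb Q$. For function fields of characteristic at least $5$, H\`{\^o}, L\^e H\`ung and Ng\^o \cite{HLN} proved this up to an error vanishing as $q\to\infty$, and Bhargava, Shankar and Wang \cite{BSW} obtained the exact value. Bhargava, Shankar and Swaminathan \cite{BSS} showed that the second moment over $\mathbb Q$ is at most $15$, with equality conditional on a tail estimate. Feng, Landesman and Rains \cite{FLR} computed higher moments away from the characteristic, with $q\to\infty$ before the height.

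Our algebraic starting point is Kramer's descent \cite{Kr}; see also \cite{Ul,Vo}. Kramer describes the second descent through an alternating pairing on the Selmer group of the Verschiebung. Shukla \cite{Sh} has recast this in flat cohomology and identified the pairing with the Cassels--Tate pairing. Lemma \ref{lem:descent} and the pairing in Lemma \ref{lem:iso} are versions of their results, which we derive in the form we need. Expanding moments in characters, with main terms indexed by isotropic subspaces, goes back to Heath-Brown \cite{HB}; see also \cite{FK}.

\subsubsection*{\bf New Ideas in Characteristic 2}
Fix the Weierstrass coefficient $a_1$, which has degree $d$ for a curve of height $d$.
\begin{enumerate}
\item We express Kramer's pairing, in the manner of a R\'edei symbol, through Frobenius elements at the primes of the discriminant $\Delta$ in Heisenberg extensions ramified only along $a_1$. Now $\Delta$ has degree $12d$ and essentially fills out residue classes modulo $a_1^4$. The Riemann hypothesis for curves then saves a factor $q^{5d/2}$, and the second moment requires $q^{2d}$.
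\item Reciprocity for quadratic twists produces further sums, in which the Riemann hypothesis saves only $q^{2d}$. We gain more by cutting them into quadratic Gauss sums over sections of rank $4$ vector bundles.
\item Curves with very degenerate reduction, and curves with $a_1=0$, can have Selmer groups exponentially large in $d$. We prove that they do not contribute.
\end{enumerate}

\subsubsection*{\bf Paper Organization}
Section \ref{s:conv} fixes notation. Section \ref{s:descent} writes $\#\Sel_2(E)$ as a character sum, and Section \ref{s:avg} averages it. Section \ref{s:twist} treats the sums in (2), and Section \ref{s:ss} treats $a_1=0$. Section \ref{s:proof} deduces the results above.

\subsubsection*{\bf Brief Comparison with \cite{Ach}}
The main theorem of \cite{Ach} is that $\limsup_d\Av_d(\#\Sel_2)\le1+2\zeta_B(2)\zeta_B(10)$, in every characteristic. This bound always exceeds $3$, and is about $6.35$ for $\F_2(t)$. We use the same family, height and weights. We rely on the count of elliptic curves in \cite{Ach}, but not on its parametrization of Selmer elements.

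\section{\bf Conventions}\label{s:conv}

\subsubsection*{\bf Places and differentials}
A place $v$ has completion $K_v$, valuation ring $O_v$, uniformizer $\pi$, and residue field $\kappa(v)$ of order $q_v$. Put $\Omega_v=O_v\,\dd\pi$. In local computations, line bundles are trivialized. We set
\[\wp(s)=s^2+s,\qquad\psi_v(\eta)=(-1)^{\Tr_{\kappa(v)/\F_2}\Res_v\eta}.\]
The Cartier operator $\Ca$ satisfies $\psi_v\circ\Ca=\psi_v$, and its fixed points are the logarithmic forms $\dlog z=\dd z/z$. The character of $K_v^\times$ attached to the Artin--Schreier class of $\alpha$ is $z\mapsto\psi_v(\alpha\dlog z)$. Cohomology of group schemes is fppf cohomology.

We use Serre duality in the following form. Finitely many principal parts of $\VV^\vee\otimes\Omega_B$ come from a rational section with no other poles if and only if they annihilate $\HH^0(\VV)$ under the residue pairing.

\subsubsection*{\bf Asymptotics}
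Throughout, $d$ is large in terms of $K$, and $\E$ denotes a uniform average. Implied constants in exponents depend only on $K$. We write $X\lesssim Y$ for $|X|\le q^{o(d)}Y$, and put $|D|=q^{\deg D}$ for a divisor $D$. The following standard bounds will be used freely. If $D$ is effective of degree $O(d)$, then $2^{\#\supp D}\lesssim1$, and $\lesssim1$ effective divisors of degree $O(d)$ are supported on $D$. We have $\sum_{\deg D\le3d}|\rad D|^{-1}\lesssim1$. There are $O(q^{n/2})$ squarefull effective divisors of degree $n$.

\subsubsection*{\bf Weierstrass equations}
For $\LL\in\Pic^d(B)$, let $\WW=\WW(\LL)$ be the set of equations
\[W:\ y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,\qquad a_i\in\HH^0(\LL^i).\]
Let $\one_{\min}$ indicate that $W$ is minimal with $\Delta\ne0$. By \cite[Section 3]{Ach}, a curve $E$ with Hodge bundle $\LL$ has $(q-1)q^{6d+3-3g}/\#\Aut(E)$ minimal equations. Thus
\begin{equation}\label{eq:weights}
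\sum_{\Ht(E)=d}\frac{F(E)}{\#\Aut(E)}=\frac{q^{10d+2-2g}}{q-1}\sum_{\LL\in\Pic^d(B)}\E_{W\in\WW}\,\one_{\min}F(W).
\end{equation}
It is also shown there that this is $\asymp q^{10d}$ for $F=1$. From now on we fix $\LL$ and write $a=a_1$, $c=a_3$.

\section{\bf A Character Sum for the 2-Selmer Group}\label{s:descent}

In Sections \ref{s:descent}--\ref{s:twist} we assume $a\ne0$. We have
\begin{equation}\label{eq:disc}
\Delta=c^4+a^3c^3+a^4b_8,\qquad b_8=a_4^2+aca_4+c^2a_2+a^2a_6.
\end{equation}
Assume in this section that $\Delta\neq0$. In the coordinates $X=(ax+c)/a^3$ and $Y=(a^3y+a^2a_4+c^2)/a^6$, the curve $E$ is
\[Y^2+XY=X^3+\tau X^2+b,\qquad\tau=(aa_2+c)/a^3,\qquad b=\Delta/a^{12}.\]

\subsection{Explicit Descent}
Let $F$ be a global or local field over which $W$ is defined. Put
\[Z(F)=\{(\alpha,\eta)\in F\times\Omega_F:\eta+\Ca\eta=\Ca(\alpha\dlog b)\},\qquad\partial s=(\wp(s),s\dlog b).\]
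If $\wp(u)=\alpha$, the defining equation says that $\eta+u\dlog b$ is fixed by $\Ca$.

\begin{lemma}\label{lem:descent}
There is a canonical isomorphism $\HH^1(F,E[2])\cong Z(F)/\partial F$. The Kummer class of an affine point $P=(x,y)$ is represented by $(\alpha_P,\eta_P)=(h/a^2,aU/\Delta)$, where
\begin{equation}\label{eq:U}
h=x+a_2,\qquad U=(\gamma_0+\gamma_1)\big(a\,\dd(a_4+ay)+\phi\,\dd h\big)+a^2\phi h\,\dd(a\phi),
\end{equation}
with $\phi=ax+c$, $\gamma_0=c^2+a^2(a_4+ay)$ and $\gamma_1=a^3\phi$. Moreover $\eta_P+u\dlog b=\dlog\gamma$ for an element $\gamma$ of norm $b$ in $F[u]/(\wp(u)-\alpha_P)$.
\end{lemma}

\begin{proof}
The invariant derivation $X\mapsto X$, $Y\mapsto X^2+Y$ is idempotent, and identifies the kernel of Frobenius with $\mu_2$. The other component $\{X=0,\ Y^2=b\}$ of $E[2]$ is the $\mu_2$-torsor of square roots of $b$.

Given an $E[2]$-torsor $T$, present $T/\mu_2$ as $\wp(u)=\alpha$. Let $\gamma\in F[u]^\times$ represent the $\mu_2$-torsor $T\to T/\mu_2$. The involution $u\mapsto u+1$ multiplies $\gamma$ by $b$ up to squares, so $\eta=\dlog\gamma+u\dlog b$ lies in $\Omega_F$. This defines a homomorphism to $Z(F)/\partial F$. If $(\alpha,\eta)=\partial s$, then the fibre over $u=s$ has a rational point, so the map is injective. It is clearly onto if $b$ is a square, since $E[2]$ then splits. Otherwise $E[2](F^{\rm sep})=0$, so $\HH^1(F,E[2])$ is the group of Galois invariants of $\dlog(F^{\rm sep})^\times/\langle\dlog b\rangle$. This group contains $\eta+u\dlog b$ for every $(\alpha,\eta)\in Z(F)$, which gives surjectivity.

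By the doubling formula, $\{Q:2Q=P\}$ is given by $\wp(u)=X+\tau=h/a^2$ and $X_Q^2=Y+Xu$, where $u+1$ is the slope of the tangent at $Q$. So we may take $\gamma=Y+Xu=(\gamma_0+\gamma_1u)/a^6$, which has norm $b$. Since $\dd u=\dd h/a^2$, the coefficient of $1$ in $\dlog\gamma$, in the basis $1,u$, is $aU/\Delta$.
\end{proof}

The element $\partial(s/a)$ also has the form $(h/a^2,aU/\Delta)$, with
\begin{equation}\label{eq:Us}
h=s^2+as,\qquad U=s\big(c^2\,\dd(ac)+a^2\,\dd b_8\big).
\end{equation}

\subsection{Local Conditions}
Let $W$ be an equation over $O_v$, and put $m=m_v=\ord_va$ and $n=n_v=\ord_v\Delta$. Let $Z_v\subset Z(K_v)$ be the preimage of the Kummer image. Let $V_v$ be its projection to $K_v$, and let $N_v=\{\eta:(0,\eta)\in Z_v\}$. These are the local images for descent by Verschiebung and by Frobenius.

\begin{rec}[Local duality; {\cite{Kr}, \cite[III.6.10, III.7.8]{Mi}}]
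The groups $V_v/\wp(K_v)$ and $N_v\subset\dlog K_v^\times$ are exact annihilators under $(\beta,\eta)\mapsto\psi_v(\beta\eta)$.
\end{rec}

Put $H_v=a^{-2}O_v$. Then $V_v\subset H_v+\wp(K_v)$. This is clear for the classes of integral points. For the other points, use
\[x+a_2=(y/x)^2+a(y/x)+(cy+a_4x+a_6)/x^2,\]
whose last term is integral. By duality, $N_v$ contains every logarithmic form in $a^2\Omega_v$.

\begin{notn}
Let $\Lambda_v$ be the image of $\{(\alpha,\eta)\in Z_v:\alpha\in H_v\}$ in $H_v\times(\Omega_{K_v}/a^2\Omega_v)$. For $\alpha,\beta\in H_v$, put
\[\Theta_v(\alpha,\beta)=\sum_{\eta:\,(\alpha,\eta)\in\Lambda_v}\psi_v(\beta\eta),\qquad\iota_v=\Theta_v(0,0).\]
\end{notn}

By duality, $\iota_v=[H_v:V_v\cap H_v]\le[H_v:\wp(a^{-1}O_v)]=2q_v^m$. Also $\Theta_v(\alpha,\beta)=\pm\iota_v$ if $\alpha,\beta\in V_v$, and $\Theta_v(\alpha,\beta)=0$ otherwise.

\begin{lemma}\label{lem:local}
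\begin{enumerate}
\item Let $n=0$. Then $\Lambda_v=O_v\times0$ if $m=0$, and $\Lambda_v=\{(h/a^2,a\,\dd h/c):h\in O_v\}$ if $m>0$.
\item Let $m=0<n$, and put $\Lambda'_v=\partial O_v+(0\times\F_2\dlog\pi)$. This group depends only on $n$. It meets $\Lambda_v$ in a subgroup of index at most $2$ in $\Lambda_v$. If $n=1$, then $\Lambda_v=\Lambda_v'=\partial O_v$.
\item Let $W$ be minimal and $m+n>0$. The second coordinates of $\Lambda_v$ lie in $\pi^{-n}\Omega_v$. Changing $a_2,c,a_4,a_6$ by multiples of $\pi^{6(m+n)}$ preserves $\Lambda_v$, $n$ and minimality.
\end{enumerate}
\end{lemma}

\begin{proof}
The non-integral points form a subgroup. So if there is an integral point, the integral points generate $E(K_v)$. In that case $\Lambda_v$ is generated by the classes \eqref{eq:U} and \eqref{eq:Us} with $x,y,s\in O_v$.

(1) To prove that $\Lambda_v$ lies in the stated group, we may make an unramified extension and so assume there is an integral point. Every generator has $U\in\Omega_v$. If $m>0$, it also has $U\equiv c^3\,\dd h$ modulo $a$, while $\Delta\equiv c^4$. The inclusion follows. It gives $\iota_v=1$, so $V_v\supset H_v$ and equality holds.

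(2) If $\alpha=\wp(s)$, then $\eta+s\dlog b$ is logarithmic, and $[O_v:\wp(O_v)]=2$. Applying $\psi_v$ to the equation defining $Z(K_v)$ gives $\psi_v(\alpha\dlog b)=1$. For $n=1$ this forces $\alpha\in\wp(O_v)$.

(3) We may assume $n\ge2$. There is an integral point: the reduction has a smooth affine rational point unless it is a split node over $\F_2$, and in that case we use a non-identity component. The partial derivatives of $W$ at an integral point are $\phi$ and $\phi_1=x^2+a_4+ay$. Since $\gamma_0=\phi^2+a^2\phi_1$, we have $\Delta=\gamma_0^2+\gamma_0\gamma_1+a^4\phi^2h\in(\phi,\phi_1)^2$.

Put $N=6(m+n)$. By Hensel's lemma, each integral point of either equation is congruent modulo $\pi^{N-n}$ to one of the other. Corresponding generators then have the same $\eta$ modulo $a^2\Omega_v$. Their first coordinates differ by $\wp(s)$ with $s\in\pi^{N-n-2m}O_v$, and $s\dlog b\in a^2\Omega_v$. So $\Lambda_v$ is unchanged. Finally, minimality depends only on $W$ modulo $\pi^6$.
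\end{proof}

\subsection{The Global Formula}
Put $H=a^{-2}\HH^0(\LL^2)\subset K$. Its image $A$ in $K/\wp(K)$ has order $2q^d$. We record that
\begin{equation}\label{eq:coker}
H\to\prod_{v\mid a}H_v/O_v\quad\text{has cokernel }\HH^1(\mathscr O_B),\text{ of order }q^g.
\end{equation}

\begin{prop}\label{prop:formula}
We have $\#\Sel_2(E)/\#E[2](K)=q^d\,\E_{\alpha,\beta\in H}\prod_v\Theta_v(\alpha,\beta)$.
\end{prop}

\begin{proof}
Serre duality and the vanishing of $\HH^0(\Omega_B\otimes\LL^{-2})$ give
\begin{equation}\label{eq:count}
\E_{\beta\in H}\prod_v\Theta_v(\alpha,\beta)=\#\{\eta\in\Omega_K:(\alpha,\eta)\in\Lambda_v\text{ for all }v\}.
\end{equation}
Take such an $\eta$, and write $\eta=\eta_v+a^2\vartheta_v$ with $(\alpha,\eta_v)\in Z_v$ and $\vartheta_v\in\Omega_v$. The global form $\eta+\Ca\eta+\Ca(\alpha\dlog b)$ equals $a^2\vartheta_v+a\,\Ca\vartheta_v\in a\Omega_v$ for every $v$, so it vanishes. Thus $(\alpha,\eta)\in Z(K)$. Each $a^2\vartheta_v$ is then logarithmic, hence in $N_v$, so $(\alpha,\eta)$ represents a Selmer class.

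Conversely, since $V_v\subset H_v+\wp(K_v)$ and $\HH^1(\LL)=0$, every Selmer class has a representative with $\alpha\in H$. These representatives form a coset of $\partial(a^{-1}\HH^0(\LL))$, which has order $q^{-d}\#H/\#E[2](K)$.
\end{proof}

For $\bt=(\alpha_i,\beta_i)_{i\le r}\in H^{2r}$, write $\Theta_v(\bt)=\prod_i\Theta_v(\alpha_i,\beta_i)$. Call $\bt$ \emph{isotropic} if $\sum_i\alpha_i\wedge\beta_i=0$ in $\bigwedge^2A$. This means that the associated map $A^\vee\to\F_2^{2r}$ has isotropic image for the standard symplectic form. There are $C_r$ Lagrangian subspaces in $\F_2^{2r}$. So a subgroup of $A$ of order $s$ contains $C_rs^r+O(s^{r-1})$ isotropic tuples.

\begin{lemma}\label{lem:iso}
Let $s_F$ be the number \eqref{eq:count} for $\alpha=0$, and let $s_V=2s_Fq^d/\prod_v\iota_v$. For $r=1,2$,
\[I_r(W):=q^{rd}\,\E_{\bt}\,\one_{\bt\text{ isotropic}}\prod_v\Theta_v(\bt)=(s_F/2)^r\big(C_r+O(1/s_V)\big).\]
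If $E[2](K)=0$, then $\dim\Sel_2(E)\equiv\log_2(q^d\prod_v\iota_v)\pmod2$.
\end{lemma}

\begin{proof}
Let $A_V\subset A$ consist of the classes lying in every $V_v$. By \eqref{eq:count}, it has order $s_V$. For $\alpha,\beta$ above $A_V$, put $\langle\alpha,\beta\rangle=\prod_v\psi_v(\beta\eta_v)$, where $(\alpha,\eta_v)\in Z_v$. This is bilinear. It is trivial for $\alpha\in\wp(K)$, by the residue theorem.

We claim that it is alternating. Let $\wp(u)=\alpha$ with $u\notin K$. By Lemma \ref{lem:descent}, $\eta_v=\Tr((u+1)\dlog\gamma_v)$ for some $\gamma_v\in(K_v\otimes K(u))^\times$ of norm $b$. The Artin--Schreier character of $\alpha(u+1)$ over $K(u)$ is Galois invariant. It is therefore the restriction of a character $\chi$ of the Galois group of $K$. Hence $\psi_v(\alpha\eta_v)=\chi_v(b)$, and reciprocity gives $\langle\alpha,\alpha\rangle=1$.

So the pairing descends to $A_V$, and every isotropic tuple above $A_V$ contributes $\prod_v\iota_v^r$. This proves the formula for $I_r$. If $E[2](K)=0$, Proposition \ref{prop:formula} shows that $\#\Sel_2(E)$ is $s_F/2$ times the order of the radical. That order is $s_V$ divided by a power of $4$.
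\end{proof}

\section{\bf Averaging over Weierstrass Equations}\label{s:avg}

Fix $a\ne0$, and let $\WW_a\subset\WW$ consist of the equations with this $a$. Local equations with this $a$ form the space $O_v^4$, which has its Haar probability measure. Let $S$ be a set of places of total degree $O(d)$ containing the zeros of $a$.

\subsection{Three Analytic Lemmas}
For $v\in S$, let $\Phi_v$ be a locally constant function of a local equation. Assume it is invariant under the substitutions $(x,y)\mapsto(x+x_0,y+sx+y_0)$ over $O_v$. For $\omega\in\Omega_K$, push the measure $\Phi_v\psi_v(\tau\omega)\,dW$ forward along $\Delta$, and call the resulting density $w_v^\omega$.

\begin{lemma}\label{lem:poisson}
For any function $G$ on $\HH^0(\LL^{12})$,
\[\E_{W\in\WW_a}G(\Delta)\prod_{v\in S}\Phi_v(W)=\sum_\omega\E_{\Delta\in\HH^0(\LL^{12})}G(\Delta)\prod_{v\in S}w_v^\omega(\Delta).\]
Here $\omega$ runs over the logarithmic forms regular outside $S$. There are at most $2^{\#S+g}\lesssim1$ of them.
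\end{lemma}

\begin{proof}
Translating $x$ preserves $\tau$, so we may assume $a_2=0$ and $\tau=c/a^3$. Then $(\Delta,c,a_4)$ determines $a_6$. Put $f_v(\Delta,c,a_4)=q_v^{6m_v}\one_{a_6\in O_v}\Phi_v$. Translating $y$ shows that $f_v$ depends on $a_4$ only modulo $a$, and $\HH^0(\LL^4)$ surjects onto the residues modulo $a$. So the left side is
\[\E_\Delta G(\Delta)\,\E_{c\in\HH^0(\LL^3)}\prod_v\int_{O_v}f_v(\Delta,c,a_4)\,da_4.\]
By Serre duality, the characters of $\prod_{v\in S}O_v$ trivial on $\HH^0(\LL^3)$ are $c\mapsto\prod_v\psi_v(c\omega/a^3)$, with $\omega$ regular outside $S$, each occurring once. Poisson summation in $c$ gives the formula, summed over all such $\omega$.

The substitution $y\mapsto y+sx$ adds $\wp(s/a)$ to $\tau$. Hence $w_v^\omega=0$ unless $\omega+\Ca\omega\in a\Omega_v$. If this holds for all $v\in S$, then $\omega+\Ca\omega\in\HH^0(\Omega_B\otimes\LL^{-1})=0$.
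\end{proof}

For $\bt\in H^{2r}$ with $r\le2$, and $v\nmid a$, put
\[\tr_\bt(v)=\prod_{i\le r}\ \sum_{u\in\kappa(v),\ \wp(u)=\alpha_i(v)}(-1)^{\Tr(u\beta_i(v))}.\]
By Lemma \ref{lem:local}, this equals $\Theta_v(\bt)$ when $n_v=1$. If $\Delta$ has only simple zeros outside $S$, let $G^\pm_\bt(\Delta)$ be the product of $\pm\tr_\bt(v)$ over those zeros. Otherwise let $G_\bt^\pm(\Delta)=0$.

Suppose $w$ is supported on $\pi^nO_v^\times$ and has additive period $\pi^{l}$, with $l>n$. Let $\|w\|_*$ be the sum of the absolute values of the coefficients of $z\mapsto w(\pi^nz)$ in the characters of $O_v^\times$. By Cauchy--Schwarz and Plancherel,
\begin{equation}\label{eq:CS}
\|w\|_*\le q_v^{l/2}\|w\|_{L^2(O_v)}.
\end{equation}

\begin{lemma}\label{lem:RH}
For $v\in S$, let $w_v$ be supported on $\pi^{n_v}O_v^\times$ with period $\pi^{l_v}$, where $\sum l_v\deg v=O(d)$. Then
\[\E_\Delta G_\bt^\pm(\Delta)\prod_{v\in S}w_v(\Delta)\lesssim q^{-6d}\prod_{v\in S}q_v^{-n_v/2}\|w_v\|_*\]
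in each of the following cases:
\begin{enumerate}
\item $\bt$ is not isotropic;
\item the sign is $-$;
\item for some $v$ with $m_v=1$, the function $w_v$ has mean zero on every coset of $1+\pi^4O_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the cover of $B$ given by $\wp(u_i)=\alpha_i$, $\wp(u_i')=\beta_i$ and $\wp(z)=\sum\beta_iu_i$. It is \'etale outside $a$. The maps $(u,u',z)\mapsto(u+x,u'+x',z+x\cdot u'+x'')$, with $x,x'\in\F_2^r$ and $x''\in\F_2$, make it a torsor under a Heisenberg group. Let $\rho$ be the Galois representation coming from the irreducible representation of dimension $2^r$ on which the centre acts by $-1$. Its trace at a Frobenius element is $\tr_\bt(v)$, and its conductor has degree $O(d)$.

Expand each $w_v$ in characters. Products of characters that are nontrivial on $k^\times$ contribute zero, and the others extend to ray class characters. Detect the class of $\dv\Delta$ by unramified characters. It then suffices to bound the coefficient of $T^N$ in
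\[\prod_{v\notin S}\big(1\pm\tr_\bt(v)\chi(v)T^{\deg v}\big)\]
by $\lesssim q^{N/2}$. Here $N=12d-\sum n_v\deg v$, and $\chi$ has finite order and conductor of degree $O(d)$. For fixed small $\varsigma>0$, this product is $L^S(\rho\otimes\chi,T)^{\pm1}$ times a bounded holomorphic function on $|T|\le q^{-1/2-\varsigma}$.

Suppose $\rho\otimes\chi$ has no geometric invariants. By Weil, $L^S$ is a polynomial of degree $O(d)$ whose inverse roots have modulus at most $q^{1/2}$. So the $j$th coefficient of $\log L^S$ is $O(\min(q^j,dq^{j/2}))$, and $\log L^S=O_\varsigma(d^{1-2\varsigma})$ on the disc. Cauchy's estimate gives the bound.

In case (1), the centre lies in the commutator subgroup of the image of Galois, so there are no geometric invariants. In case (3), $\chi$ is nontrivial on the fourth upper ramification group at $v$, while $\rho$ is trivial there. Indeed, $\rho$ is induced from the character of $\sum\beta_iu_i$ over $K[u_1,\dots,u_r]$. If this extension has ramification index $e$ at $v$, then its Herbrand function sends $4$ to $1+3e$, and $\sum\beta_iu_i$ has a pole of order at most $3e$. So again there are no invariants. In case (2), each geometrically trivial constituent contributes the inverse of a twisted zeta function of $B\smallsetminus S$. This is holomorphic and $\lesssim1$ on the disc.
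\end{proof}

The next proof uses Poonen's device of adding $p$th powers \cite{Po}.

\begin{lemma}\label{lem:sqfull}
Let $N\le d$. In any coset of $a^6\HH^0(\LL^6)$ in $\HH^0(\LL^{12})$, the proportion of $\Delta$ whose squarefull part $R$ away from $a$ has degree at least $N$ is $\lesssim q^{-N/2}$.
\end{lemma}

\begin{proof}
The proportion with $\dd\Delta=0$ is at most $q^{-3d}$. Otherwise, add $a^6t^2$ with $t\in\HH^0(\LL^3)$, which fixes $\dd\Delta$. Since $R$ is supported on the zeros of $\dd\Delta$, it has $\lesssim1$ possible values. Each value determines $t$ modulo a divisor of degree at least $N/2$.
\end{proof}

\subsection{Discarding Degenerate Equations}

\begin{notn}
Let $\bb(W)$ be the squarefull part of $\dv(a\Delta)$. When $a$ and $\bb$ are fixed, we take $S=\supp(\dv a)\cup\supp\bb$. The condition $\bb(W)=\bb$ prescribes $n_v$ for $v\in S$, and says that $\Delta$ has simple zeros elsewhere. On $S^\circ=S\smallsetminus\supp\bb$ we have $m_v=1$ and $n_v=0$.
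\end{notn}

\begin{prop}\label{prop:tail}
For fixed $0<\theta<1$, we have $\E_{W\in\WW}\one_{\min}\one_{a\ne0}\one_{\deg\bb>\theta d}(\#\Sel_2)^2\lesssim q^{-\theta d/16}$.
\end{prop}

\begin{proof}
\emph{Step 1: simpler local conditions.} For each local equation with $\Delta\ne0$, minimal or not, we define a group $\Lambda'_v$. If $n=0$, let $\Lambda'_v=\Lambda_v$. If $m=0<n$, use Lemma \ref{lem:local}(2).

For $m>0$ put $e=\min(m,\ord_vc)$ and $n_0=n-4e$. By \eqref{eq:disc}, $n_0\ge0$, with equality if $e<m$. If $e>0$, let $\Lambda_v^0\subset\Lambda_v$ be generated by $\partial(a^{-1}O_v)$ and the classes of integral points with smooth reduction. Put
\[\Lambda'_v=\Lambda^0_v+(\pi^{n_0}O_v\times0).\]
Both $\dd(ac)$ and $\dd b_8$ lie in $\pi^{2e}\Omega_v$, so $\dlog b\in a^2\pi^{-n_0}\Omega_v$. Hence $[\Lambda'_v:\Lambda^0_v]\le2$. For a minimal equation, $[\Lambda_v:\Lambda^0_v]$ is at most the Tamagawa number, which is at most $4$.

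Define $\Theta_v'$ from $\Lambda'_v$. The identity \eqref{eq:count} holds for these groups too. So for minimal $W$,
\[(\#\Sel_2)^2\lesssim q^{2d}\,\E_{\bt\in H^4}\prod_v\Theta'_v(\bt).\]
By \eqref{eq:count}, the right side is a sum of products of nonnegative local functions. In Lemma \ref{lem:poisson}, the term $\omega=0$ therefore dominates each of the others. For fixed $a$ and $\bb$, it remains to bound
\begin{equation}\label{eq:tail}
q^{2d}\,\E_\bt\E_\Delta G^+_\bt(\Delta)\prod_{v\in S}w^0_v(\Delta),\qquad\text{where }\Phi_v=\one_{\ord\Delta=n_v}\Theta'_v(\bt).
\end{equation}

\emph{Step 2: periods.} Let $m>0$. If $e=0$, then $\Lambda'_v$ does not involve $a_2$, so $w_v^0$ has period $a^4$. If $e>0$, let $N$ be the least even integer with $N\ge\max(2m+n_0,2n_0)$. We claim that changing $a_2$ and $a_6$ by multiples of $\pi^N$ preserves $\Lambda'_v$.

Under such a change, $\Delta$ moves by a multiple of $\pi^{4m+2e+N}$. Points with smooth reduction can be matched modulo $\pi^N$, so $h/a^2$ moves within $\pi^{n_0}O_v$. In both \eqref{eq:U} and \eqref{eq:Us}, $U$ lies in $\pi^{3e}\Omega_v$ and moves within $\pi^{3e+N}\Omega_v$; here we use that $N$ is even. So $U/(a\Delta)$ moves by a form of order at least
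\[\min(N-m-e-n_0,\ N+3m-3e-2n_0)\ge0.\]
This proves the claim. Thus $w_v^0$ has period $\pi^{4m+2e+N}$.

\emph{Step 3: sizes.} Given $(c,a_4)$, the discriminant is uniform on a coset of $a^4\pi^{2e}O_v$. By \eqref{eq:disc}, $\Delta$ determines $c$ modulo $a$, and $(\Delta,c)$ determines $a_4$ modulo $\pi^e$. So the pushforward $\nu_v$ of Haar measure has density at most $q_v^{3m+e}$ on $\pi^nO_v^\times$.

For $e>0$ put $j=N-2m-n_0$. The local equations with $\ord\Delta=n$ have measure at most $q_v^{-e-j}$. Indeed, the condition on $c$ costs $q_v^{-e}$. If $n_0>0$, then $a_4$ is determined modulo $\pi$. If $n_0>2m$, then $a_6$ is determined modulo $\pi^{n_0-2m}$. Let $\sigma_v^2$ be the mean of $|\Theta'_v(\bt)|^2$ over these equations. Then \eqref{eq:CS} bounds $q_v^{-n/2}\|w_v^0\|_*$ by $q_v^{9m/2-e}\sigma_v$ if $e>0$, and by $q_v^{7m/2}\sigma_v$ if $e=0$. In both cases
\begin{equation}\label{eq:star}
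q_v^{-n/2}\|w_v^0\|_*\le q_v^{9m/2-1}\sigma_v.
\end{equation}

For $e>0$, let $V_v'\subset H_v$ be the sum of $O_v$ and the annihilator of $\{\eta:(0,\eta)\in\Lambda_v^0\}$. For $e=0$, let $V'_v=H_v$. Put $J_v=[H_v:V'_v]$ and $J=\prod_{v\mid a}J_v$. By local duality,
\[|\Theta'_v(\alpha,\beta)|\le4J_v\one_{V'_v}(\alpha)\one_{V'_v}(\beta).\]
By \eqref{eq:coker}, the classes lying in every $V'_v$ form a subgroup of $A$ of index at least $q^{-g}J$. So for any choice of local equations,
\begin{equation}\label{eq:two}
\E_\bt\prod_{v\mid a}|\Theta'_v(\bt)|^2\lesssim1,\qquad q^{2d}\,\E_\bt\one_{\bt\text{ isotropic}}\prod_{v\mid a}|\Theta'_v(\bt)|\lesssim1.
\end{equation}

\emph{Step 4: summation.} Let $R$ be the part of $\bb$ away from $a$. For $v\in\supp R$, the function $w_v^0$ is constant on its support and bounded by $4$. By Lemma \ref{lem:RH}, \eqref{eq:star} and \eqref{eq:two}, the non-isotropic tuples contribute $\lesssim q^{d/2}|\rad\dv a|^{-1}|R|^{-1/2}$ to \eqref{eq:tail}. Summing over $\bb$ and averaging over $a$ gives $\lesssim q^{-d/2}$.

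By \eqref{eq:two}, the isotropic tuples contribute in total $\lesssim\E_a\E_\Delta\one_{\deg\bb>\theta d}\prod_{v\mid a}\nu_v(\Delta)$. Each $\nu_v$ has period $a^6$ and mean $1$. If $\deg\bb>\theta d$, then one of three divisors has degree at least $\theta d/4$: the squarefull part of $\dv a$, the divisor $R$, or the part of $\dv\Delta$ supported on $a$. The first two events have mass $\lesssim q^{-\theta d/8}$, the second by Lemma \ref{lem:sqfull}. In the third, $\dv\Delta\ge D$ for one of $\lesssim1$ divisors $D$ supported on $a$ with $\theta d/4\le\deg D\le2d$. The mass of this event is a product of local probabilities. It is $\lesssim|D|^{-1/4}$, because $\Delta$ is a monic quartic in $c$.
\end{proof}

\subsection{The Remaining Equations}
Let $\theta>0$ be small and fixed.

\begin{lemma}\label{lem:mainterm}
For $r=1,2$, we have $\E_{W\in\WW}\one_{\min}\one_{a\ne0}\one_{\deg\bb\le\theta d}|I_r(W)-C_r|\ll q^{-d+O(\theta d)}$.
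\end{lemma}

\begin{proof}
The forms counted by $s_F$ are logarithmic, are regular where $\Delta\ne0$, and vanish on $S^\circ$. They include $\dlog b$, which is nonzero since $\Delta$ has a simple zero. So $2\le s_F\lesssim1$ and $1/s_V\lesssim q^{-d+\theta d}$. By Lemma \ref{lem:iso}, it suffices to bound the probability that $s_F>2$.

Take such a form $\eta\ne0,\dlog b$, and let $D$ be its polar divisor outside $S$. After adding $\dlog b$ if necessary, $\deg D\le6d$. Given $\bb$ and $D$, there are $\lesssim1$ choices of $\eta$. There are then $\lesssim1$ choices of $a$, since its zeros lie in $\bb$ or among the zeros of $\eta$. As $a_6$ varies, $\dv\Delta\ge D$ has probability $O(|D|^{-1})$. Summing over $\bb$ and $D$ gives the bound.
\end{proof}

Now fix $a$ and $\bb$ with $\deg\bb\le\theta d$. The curves with $\bb(W)=\bb$ have $E[2](K)=0$, as $b$ is not a square. Take $\Phi_v$ to be $\Theta_v(\bt)$ on minimal local equations with $\ord\Delta=n_v$, and zero elsewhere. Put
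\[T_\omega(\bt)=\E_\Delta G^+_\bt(\Delta)\prod_{v\in S}w_v^\omega(\Delta).\]
Proposition \ref{prop:formula} and Lemma \ref{lem:poisson} give
\begin{equation}\label{eq:error}
\E_{W\in\WW_a}\one_{\min}\one_{\bb(W)=\bb}\big((\#\Sel_2)^r-I_r\big)=q^{rd}\sum_\omega\E_\bt\one_{\bt\text{ not isotropic}}T_\omega(\bt).
\end{equation}
Define $T^-_\omega(\bt)$ in the same way, using $G^-_\bt$ and $(-1)^{\log_2\iota_v}\Phi_v$.

\begin{lemma}\label{lem:T}
If $\bt$ is not isotropic, then $T_0(\bt)\ll q^{-5d/2+O(\theta d)}$. For every $\bt$, the sums $T_\omega(\bt)$ with $\omega\ne0$, and all the sums $T_\omega^-(\bt)$, are $\ll q^{-2d+O(\theta d)}$. They vanish unless $\omega$ is regular outside $\bb$.
\end{lemma}

\begin{proof}
For $v\in S$, Lemma \ref{lem:local}(3) shows that $w_v^\omega$ has period $\pi^{12(m+n)}$. It is bounded by $4q_v^{8m}$. So the places in $\bb$ contribute $q^{O(\theta d)}$ in Lemma \ref{lem:RH}.

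Let $v\in S^\circ$. Then $|w_v^\omega|\le q_v^3$, and $w_v^\omega$ is supported on the $q_v-1$ classes
\begin{equation}\label{eq:classes}
\Delta\equiv c_v^4+a^3c_v^3\pmod{a^4},\qquad c_v\in(O_v/a)^\times.
\end{equation}
By Lemma \ref{lem:local}(1), $\Theta_v(\bt)$ depends on the equation only through $c_v$. Adding $(a^2z,c^2z)$ to $(a_2,a_6)$ fixes $\Delta$ and adds $z$ to $\tau$. So $w_v^\omega=0$ if $\omega$ has a pole at $v$. Otherwise, translating $a_2$ gives
\begin{equation}\label{eq:phase}
w_v^\omega\big(\Delta(1+a^4y)\big)=w_v^\omega(\Delta)\,\psi_v(c_v^2y\omega/a^2)\qquad(y\in O_v).
\end{equation}
On each class \eqref{eq:classes}, $w_v^\omega$ is thus a multiple of a character, so $\|w_v^\omega\|_*\le q_v^4$. For $\omega=0$, the bound \eqref{eq:CS} improves this to $q_v^{7/2}$.

Now apply Lemma \ref{lem:RH}. A nonzero $\omega$ regular outside $\bb$ has at most $\theta d+2g$ zeros. It is therefore nonvanishing at some $v\in S^\circ$, and \eqref{eq:phase} puts us in case (3).
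\end{proof}

\section{\bf Cancellation in the Twisted Sums}\label{s:twist}

For $r=2$ and $\omega\ne0$, Lemma \ref{lem:T} just fails to bound \eqref{eq:error}. This section supplies the missing saving.

\begin{prop}\label{prop:twist}
Let $\eps>0$ be small in terms of $K$, and put $\theta=\eps^4$. If $\deg\bb\le\theta d$ and $\omega\ne0$, then
\[\E_{\bt\in H^4}\one_{\bt\text{ not isotropic}}T_\omega(\bt)\ll q^{-2d-\eps^3d/2}.\]
\end{prop}

We may assume that $\omega$ is regular outside $\bb$. Call $(\alpha_1,\alpha_2)$ \emph{generic} if, for each of $\alpha_1,\alpha_2,\alpha_1+\alpha_2$, the places of $S^\circ$ where it is unramified have total degree at most $\eps^3d$. By \eqref{eq:coker}, the other pairs have proportion $\lesssim q^{-\eps^3d}$. Isotropic tuples have proportion $O(q^{-2d})$. By Lemma \ref{lem:T}, it therefore suffices to bound $\E_{\beta_1,\beta_2}T_\omega(\bt)$ for a fixed generic pair.

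\begin{set}
Let $M=K(u_1,u_2)$, where $\wp(u_i)=\alpha_i$, and let $K_i=K(u_i)$. For $\beta\in H^2$, let $\Psi_\beta$ be the quadratic idele class character of $M$ attached to $\beta_1u_1+\beta_2u_2$. Fix a finite map $t:B\to\mathbb P^1$, depending only on $K$, with polar divisor $\Xi$.

Let $S_1\subset S^\circ$ consist of the places outside $\Xi$ at which $M/K$ is totally ramified of degree $4$ and $\omega$ does not vanish. Put $\mm=\sum_{v\in S\smallsetminus S_1}12(m_v+n_v)v$. Then $\deg S_1=d-O(\eps^3d)$ and $\deg\mm=O(\eps^3d)$. The field $M$ has constant field $k$ and genus $3d+O(\eps^3d)$.
\end{set}

\subsection{A Local Lattice}
For $v\in S_1$, put $\lambda_i=au_i$ and
\[\OO=O_v[\lambda_1,\lambda_2],\qquad\Gamma_v=aO_v+a\lambda_1O_v+a\lambda_2O_v+a^2\lambda_1\lambda_2O_v.\]
The Galois group acts trivially on $\OO/a\OO$. Since $a^2\OO\subset\Gamma_v\subset a\OO$, the set $1+\Gamma_v$ is a group, and it preserves $\Gamma_v$. Let $\sigma_1$ generate $\mathrm{Gal}(M/K_1)$.

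\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item $\Gamma_v$ has index $q_v^6$ in the valuation ring $O_{M,v}$. Its trace dual is $a^{-4}(O_v+a\OO)$. The norm of an element of $O_v+a\OO$ is a fourth power modulo $a^3$.
\item The local component at $v$ of every $\Psi_\beta$ is trivial on $1+\Gamma_v$.
\item For $x\in\Gamma_v$ we have $\Nm_{M/K}(1+x)=1+a^4y(x)$ with $y(x)\in O_v$, and
\[y(x+x')+y(x)+y(x')\equiv a^{-4}\Tr_{M/K}(x\,\sigma_1x')\pmod{a^2}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The discriminants of $\OO$ and $O_{M,v}$ have orders $8$ and $6$, and $[\OO:\Gamma_v]=q_v^5$. This gives the index. The trace on $\OO$ is $a^2$ times the coefficient of $\lambda_1\lambda_2$, which gives the dual. If $z\in z_0+a\OO$ with $z_0\in O_v$, then $\Nm_{M/K_1}z\in z_0^2+a^2O_v[\lambda_1]$. Hence $\Nm_{M/K}z\in z_0^4+a^3O_v$.

(2) We have $\Tr_{M/K_i}\Gamma_v=a^2O_v+a^3\lambda_iO_v$. This lattice also contains $\Nm_{M/K_i}(a\OO)$, because norms from $\OO$ are congruent to squares, and squares lie in $O_v+a\OO$. So
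\[z_i:=\Nm_{M/K_i}(1+x)=1+a^2y_0+a^3y_1\lambda_i\qquad\text{with }y_0,y_1\in O_v.\]
Since $a\,\dd\lambda_i=\dd(a^2\alpha_i)+\lambda_i\,\dd a$, we get $\dlog z_i\in a^2O_v[\lambda_i]\,\dd\pi$. Hence $\Tr_{K_i/K}(u_i\dlog z_i)\in a^2\Omega_v$. The value of $\Psi_\beta$ is $\prod_i\psi_v(\beta_i\Tr_{K_i/K}(u_i\dlog z_i))=1$.

(3) Take $i=1$ above. Then $y(x)\equiv y_1+y_0^2\pmod{a^2}$. The polarization of $x\mapsto z_1-1$ is $\Tr_{M/K_1}(x\,\sigma_1x')\in a^3O_v[\lambda_1]$. So $y_0$ is additive modulo $a$, and $y_1=a^{-4}\Tr_{K_1/K}z_1$ has the stated polarization.
\end{proof}

\subsection{Proof of Proposition \ref{prop:twist}}

\emph{Step 1: averaging over $\beta$.} Let $H'\subset H$ consist of the functions vanishing on $\mm$. It has index $q^{O(\eps^3d)}$. We average over each coset $\beta^0+H'^2$ separately. On such a coset, $w_v^\omega$ is independent of $\beta$ for $v\in S\smallsetminus S_1$, by Lemma \ref{lem:local}(3).

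For $v\notin S$, the number $\tr_\bt(v)$ is the sum of $\Psi_\beta$ over the places of $M$ of relative degree $1$ above $v$. For $v\in S_1$, the factor $\Theta_v(\bt)$ is a character of $\beta$ determined by $c_v$. So the average of $T_\omega$ over the coset is
\begin{equation}\label{eq:X}
q^{-12d+g-1}\sum_{(\Delta,D)\in\mathcal X}\mu^2(\Nm D)\,\Psi_{\beta^0}(D)\prod_{v\in S}w_v^\omega(\Delta).
\end{equation}
Here $\mu$ is the M\"obius function and the $w_v^\omega$ are formed with $\beta^0$. The set $\mathcal X$ consists of the pairs such that:
\begin{itemize}
\item $D$ is an effective divisor of $M$ prime to $S$, and $\dv\Delta=\Nm D+\sum_{v\in S}n_vv$;
\item \eqref{eq:classes} holds at every $v\in S_1$;
\item $\Psi_\beta(D)=\prod_{v\in S_1}\Theta_v(\bt)$ for all $\beta\in H'^2$.
\end{itemize}
The summands are at most $q^{3d+O(\theta d)}$. We divide them by this bound, and will show that the resulting sum is $\ll q^{7d-\eps^2d/3}$. This proves the proposition.

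\emph{Step 2: removing $\mu^2$.} We first count the pairs for which the squarefull part $R$ of $\Nm D$ has degree above $\eps^2d$. Fix $R$ and the part of $D$ above it; the latter has $\lesssim1$ values. Detect the last condition defining $\mathcal X$ by an average over $\beta\in H'^2$.

For non-isotropic tuples, apply Lemma \ref{lem:RH}. Use the weight $q_v^{-3}w_v^0$ on $S_1$, and constant weights on $(S\smallsetminus S_1)\cup\supp R$. This gives $\lesssim q^{13d/2}|R|^{-1/2}$, with sum $\lesssim q^{13d/2}$ over $R$. An isotropic tuple has $\beta_1,\beta_2\in\langle\alpha_1,\alpha_2\rangle\subset A$, so these have proportion $q^{-2d+O(\eps^3d)}$. By Lemma \ref{lem:sqfull}, at most $q^{9d-\eps^2d/2+O(\eps^3d)}$ values of $\Delta$ are involved. So the count is $\ll q^{7d-\eps^2d/2+O(\eps^3d)}$.

We may therefore replace $\mu^2(\Nm D)$ by the sum of $\mu(R)$ over effective $R$ with $2R\le\Nm D$ and $\deg R\le\eps^2d$. Fix one such $R$. It suffices to bound the normalized sum over the pairs with $2R\le\Nm D$, without the factor $\mu^2$, by $O(q^{7d-\eps d/3})$.

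\emph{Step 3: cutting into affine spaces.} Let $\NN$ run over the classes of line bundles on the curve of $M$, each taken with every isomorphism $\Nm\NN\cong\LL^{12}(-\sum n_vv)$. Each pair is $(\Nm\xi,\dv\xi)$ for exactly $q-1$ choices of $\NN$ and $\xi\in\HH^0(\NN)$. Call these sections \emph{admissible}.

Each quadratic character $\chi$ of $\mathrm{Gal}(M/K)$ has conductor of degree at most $2d$. The proof of Lemma \ref{lem:RH} gives $L(\chi,q^{-1})\lesssim1$. By the class number formula, there are $\lesssim q^{3d}$ choices of $\NN$. Moreover $\lesssim q^{2d}$ of them have a given norm to a given quadratic subfield, since the norm map on $\Pic^0$ has cokernel of order at most $2$.

View $\NN$ as a rank $4$ bundle on $B$. For admissible $\xi$, let $\VV\subset\NN$ equal $\xi\Gamma_v$ at $v\in S_1$ and $\NN(-\mm-2R)$ elsewhere. Its Euler characteristic is
\[12d-3d-6d+O(\eps^2d)=3d+O(\eps^2d).\]
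Replace $\xi$ by $\xi(1+x)$, where $\xi x\in\HH^0(\VV)$. By Lemma \ref{lem:lattice}, this preserves every $c_v$. By reciprocity it preserves every $\Psi_\beta(D)$, since outside $S_1$ the conductor of $\Psi_\beta$ divides $\mm$. It also preserves $w_v^\omega(\Delta)$ for $v\notin S_1$, and the condition $2R\le\Nm D$. So the admissible sections are partitioned into \emph{cells} $\xi+\HH^0(\VV)$.

We claim that each $\NN$ has at most $q^{d+O(\eps^2d)}$ cells. Fix the $c_v$ and the class of $\xi$ modulo $\mm+2R$, in $q^{d+O(\eps^2d)}$ ways. The ratio of two such sections gives an element of
\[\mathcal G=\prod_{v\in S_1}O_{M,v}^\times/(1+\Gamma_v),\qquad\#\mathcal G=\prod_{v\in S_1}(q_v-1)q_v^5.\]
This element is trivial exactly when the two sections share a cell. It is killed by all characters of the norm modulo $a^4$, of which there are at least $\prod(q_v-1)q_v^3/4$. It is also killed by $\Psi_\beta$ for $\beta\in H'^2$.

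Suppose $\Psi_\beta$ factors through the norm on $O_{M,v}^\times$. Then its local component is Galois invariant, so $\beta_1,\beta_2\in\langle\alpha_1,\alpha_2\rangle$ modulo $\wp(K_v)$. By \eqref{eq:coker}, this holds at all $v\in S_1$ for a proportion at most $q^{-2d+O(\eps^3d)}$ of $H'^2$. So the common kernel of all these characters has order $q^{O(\eps^3d)}$, which proves the claim.

\emph{Step 4: unbalanced cells.} Put $\ell=\lceil\eps d\rceil$ and $\ell'=(4\deg t)^2\ell$. Call a cell \emph{unbalanced} if $\HH^1(\VV(-(\ell'+1)\Xi))\ne0$. The number of its elements is at most $q^{3d+O(\eps^2d)}$ times the number of nonzero vectors $\varphi$ in the dual of this $\HH^1$.

Through the trace pairing, $a^4\varphi$ is a regular section of $\NN^{-1}\otimes\LL^4\otimes\mathscr P$, where $\mathscr P=\Omega_B(\mm+2R+(\ell'+1)\Xi)$. Its norm is a nonzero section of $\LL^4\otimes\mathscr P^4(\sum n_vv)$, a fixed bundle of degree $4d+O(\eps d)$. By Lemma \ref{lem:lattice}(1) and \eqref{eq:classes}, this norm is a fourth power modulo $a^3$ at every $v\in S_1$. There are $q^{2d+O(\eps d)}$ such sections. Each one leaves $\lesssim1$ choices for the divisor of $a^4\varphi$, hence for $(\NN,\varphi)$. By Step 3, the unbalanced cells contain at most $q^{6d+O(\eps d)}$ elements in all.

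\emph{Step 5: Gauss sums.} There are at most $q^{4d+O(\eps^2d)}$ other cells, each with $q^{3d+O(\eps^2d)}$ elements. Fix one. For $v\in S_1$, consider the alternating $K_v$-bilinear form
\[\Upsilon_v(\xi x,\xi x')=c_v^2a^{-6}\Tr_{M/K}(x\,\sigma_1x')\,\omega.\]
By \eqref{eq:phase} and Lemma \ref{lem:lattice}(3), our summand on the cell is a constant times $(-1)^Q$. Here $Q$ is a quadratic function on $\HH^0(\VV)$. Its polarization is the trace to $\F_2$ of the $k$-bilinear form $\sum_v\Tr_{\kappa(v)/k}\Res_v\Upsilon_v$. If this form has rank above $\ell$, the Gauss sum saves $q^{\ell/2}$. Such cells contribute at most $q^{7d-\eps d/2+O(\eps^2d)}$.

\emph{Step 6: cells of small rank.} Suppose the rank is at most $\ell$. Write $t_*\VV=\bigoplus_i\mathscr O(d_i)$; since the cell is balanced, $d_i\ge\ell'$. On the summands $i,j$ the form is $(p,p')\mapsto\Phi_{ij}(pp')$, for a linear form $\Phi_{ij}$ on the polynomials in $t$ of degree at most $d_i+d_j$.

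We apply Sylvester's theorem on Hankel matrices \cite[Section 1.3]{IK}. Since the rank is at most $\ell\le\min(d_i,d_j)$, it gives a polynomial $f_{ij}\ne0$ of degree at most $\ell$ with $\Phi_{ij}(f_{ij}p)=0$ whenever $\deg p\le d_i+d_j-\ell$. Put $f=\prod f_{ij}$. Then the principal parts $f\Upsilon_v$ annihilate the image of
\[\HH^0\big((t_*\VV\otimes t_*\VV)(-\ell')\big)\longrightarrow\HH^0\big(\textstyle\bigwedge^2\VV(-\ell'\Xi)\big).\]
This map is onto. Indeed, the kernel of the untwisted map of sheaves is generated by the tensors $zx\otimes x'-x\otimes zx'$ and $zx\otimes x$, with $z\in t_*\mathscr O_B$. It is thus a quotient of a sum of line bundles of degree at least $2\ell'-O(1)$, and its twist by $-\ell'$ has no $\HH^1$.

By Serre duality, there is a global alternating form $\Upsilon$ on the generic fibre of $\VV$, with values in $\Omega_K$, such that $\Upsilon-f\Upsilon_v$ is integral for each $v\in S_1$. Its other poles are bounded by $\ell'\Xi$. It is nonzero, because $f$ is a unit at some $v\in S_1$, and there $\Upsilon_v(\xi a\lambda_1,\xi a\lambda_2)=c_v^2\omega/a^2$ has a pole.

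Write uniquely $\Upsilon(x,x')=\sum_\sigma\Tr_{M/K}(g_\sigma\,x\,\sigma x')$, summed over $\mathrm{Gal}(M/K)$. For a form $\varphi\wedge\varphi'$ built from dual vectors, $g_\sigma=\varphi\,\sigma\varphi'+\varphi'\sigma\varphi$. Hence $g_1=0$. For $\sigma\ne1$, the element $g_\sigma$ is a rational section of $\Nm_{M/M^\sigma}\NN^{-1}\otimes\Omega_B$. If $\varphi,\varphi'\in a^{-4}(O_v+a\OO)$, the same formula gives $g_\sigma\in a^{-6}\OO$, and this bound also holds for $f\Upsilon_v$. So for some $\sigma\ne1$, the element $a^6g_\sigma$ is a nonzero regular section of
\[\Nm_{M/M^\sigma}\NN^{-1}\otimes\LL^6\otimes\Omega_B(2\mm+4R+\ell'\Xi).\]
This line bundle on the curve of $M^\sigma$ has degree $-12d+12d+O(\eps d)$. Being effective, it lies in one of $q^{O(\eps d)}$ classes. By Step 3, there are $q^{2d+O(\eps d)}$ possibilities for $\NN$. So these cells contain at most $q^{6d+O(\eps d)}$ elements.

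Steps 4--6 give the bound required at the end of Step 2.\qed

\section{\bf Supersingular Curves}\label{s:ss}

The equations with $a=0$ have density $q^{g-1-d}$. After translating $x$, they become $y^2+cy=x^3+a_4x+a_6$, with $\Delta=c^4$.

\begin{prop}\label{prop:ss}
Over these equations, $\E_{c,a_4,a_6}\one_{c\ne0}(\#\Sel_2)^2\lesssim q^{d/2}$.
\end{prop}

\subsection{Descent}
Let $W_2$ be the group of Witt vectors of length $2$, with law $(s,w)+(s',w')=(s+s',w+w'+ss')$. Let $\varphi(s,w)=(s^2,w^2+cs)$, an isogeny of $W_2$.

In the parameter $z=x/y$, we have $E[2]=\{z^4=0\}$. Put $s=(x^2+a_4)/c$. By the addition formula, translation by $z$ sends $(s,x)$ to $(s+cz^2,x+cz+csz^2)$, which is $(s,x)+(cz^2,cz)$. This identifies $E[2]$ with $\ker\varphi$. Since $x(2Q)=s(Q)^2$, we get
\[\HH^1(F,E[2])=W_2(F)/\varphi W_2(F),\qquad\text{with Kummer map }(x,y)\mapsto(x,a_4).\]

Every local Kummer class has a representative in $W_2(O_v)$. For $v\mid c$, this is because integral points generate. For $v\nmid c$, the identification above holds over $O_v$. As $\HH^1(\LL)=\HH^1(\LL^2)=0$, every Selmer class has a representative $(h,\vartheta)\in\HH^0(\LL^2)\times\HH^0(\LL^4)$.

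The map $(h,\vartheta)\mapsto(h,\eta)$, with $\eta=\dd\vartheta+h\,\dd h$, is additive, and its kernel lies in the image of $\varphi$. Each Selmer class gives $\#\HH^0(\LL)$ pairs $(h,\eta)$, all with the same $\dd h$, and different classes give different pairs.

For $v\mid c$, let $\Lambda_v\subset O_v\times\Omega_v/c^2\Omega_v$ be the image of the integral representatives of Kummer classes. Put $\Theta_v(h,\beta)=\sum_{(h,\eta)\in\Lambda_v}\psi_v(\beta\eta/c^2)$ and $\iota_v=\Theta_v(0,0)$. Then $|\Theta_v|\le\iota_v$. As in \eqref{eq:count}, $\E_{\beta\in\HH^0(\LL^2)}\prod_{v\mid c}\Theta_v(h,\beta)$ counts the $\eta\in\HH^0(\LL^4\otimes\Omega_B)$ satisfying these local conditions. In particular, at most $\prod\iota_v$ Selmer classes have a given $\dd h$.

For $\bt=(h_1,\beta_1,h_2,\beta_2)\in\HH^0(\LL^2)^4$, put
\[P=\dd h_1\,\dd h_2\big((\dd h_1)^3+(\dd h_2)^3\big),\qquad P'=\sum_i\dd h_i\,\dd\beta_i(\dd h_i+\dd\beta_i).\]
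At most $5\,\#\Sel_2\prod\iota_v$ pairs of Selmer classes have $P=0$. Therefore
\begin{equation}\label{eq:ss}
(\#\Sel_2)^2\le25\prod_{v\mid c}\iota_v^2+2q^{2d}\,\E_\bt\one_{P\ne0}\prod_{v\mid c}\Theta_v(\bt).
\end{equation}
The right side is nonnegative, and depends on $a_6$ only through $\prod_{v\mid c}O_v/\{t^2+ct\}$. The image of $\HH^0(\LL^6)$ in this group has index at most $q^g2^{\#\supp\dv c}\lesssim1$. So we may let $a_6$ be uniform in $O_v$, independently at each $v\mid c$.

\subsection{Local Estimates}
Let $e=\ord_vc\ge1$. A prime denotes $\dd/\dd\pi$ in this subsection.

\emph{A general bound.} Let $W^{(2)}$ be the equation with squared coefficients. Suppose its discriminant exceeds the minimal one in order by $12j$. The group counted by $\iota_v$ is the image of $E^{(2)}(K_v)$ under descent by Frobenius. A point with smooth reduction on $W^{(2)}$ gives a torsor over $O_v$ under $\{z^2=0\}=\alpha_2$. Its class is $(0,\vartheta)$ with $\vartheta\in c^2O_v$, so $\eta\in c^2\Omega_v$. Such points have index at most $4q_v^j$, as the reduction is not multiplicative. Hence $\iota_v\le4q_v^j$.

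Taking square roots, $W$ can be transformed over $O'=O_v[\pi^{1/2}]$ so that $\ord a_i\ge ij/2$ for all $i$. Thus $3j\le2e$, and there are $s\in O'/\pi^{j/2}$ and $t\in O'/\pi^{3j/2}$ with
\[a_4\equiv s^4+cs\pmod{\pi^{2j}},\qquad a_6\equiv s^6+a_4s^2+t^2+ct\pmod{\pi^{3j}},\]
where $s$ runs over $q_v^j$ fixed representatives. Fix $a_4$ and $s$. Since $a_6$ and $t^2$ lie in $O_v$, at most a proportion $q_v^{-\max(0,3j-e)}$ of the $q_v^{3j}$ values of $t$ can occur. So this number bounds the probability of the condition on $a_6$.

As $\sum2j_v\deg v\le4d$, any given congruences of this kind on the global section $a_4$ hold with probability at most $q^g\prod q_v^{-2j_v}$. When we average $\prod\iota_v^2$ over $(a_4,a_6)$, the place $v$ therefore contributes at most
\begin{equation}\label{eq:gen}
16\sum_{0\le j\le2e/3}q_v^{j-\max(0,3j-e)}\le16(e+1)q_v^{\lfloor e/3\rfloor}.
\end{equation}
In particular $\E_{c,a_4,a_6}\prod\iota_v^2\lesssim1$.

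\emph{A sharper bound.} Suppose $PP'$ does not vanish at $v$. We claim that $v$ contributes $O((e+1)q_v^{e/2-1})$ to the average of $\prod\Theta_v(\bt)$. For $e\ne1,3$ this follows from \eqref{eq:gen}.

A non-integral point has $x\in K_v^2+\pi^2O_v$. Since $h_i'$ is a unit, a Kummer class above $h_i$ must come from an integral point, with $x=h_i+s^2$. Differentiating the equation gives
\begin{equation}\label{eq:der}
(cy)'=(x^2+a_4)h_i'+a_4'x+a_6'.
\end{equation}

Let $e=3$. Only the term $j=1$ in \eqref{eq:gen} is too large, and there $a_4'\in\pi^2O_v$. By \eqref{eq:der}, the residues of $x$ and $a_6$ determine $a_6'$ modulo $\pi^3$. So, given the residue of $a_6$, at most $q_v$ of the $q_v^2$ values of $a_6'$ modulo $\pi^3$ allow $\Theta_v\ne0$. This gains the required factor $q_v^{-1}$.

Let $e=1$, and take $\pi=c$. Then $\eta/\dd\pi=a_4'+h_ih_i'+(h_is^2+cs)'$. Modulo $\pi^2$, the last term is the constant $p_is+s\cdot0$ replaced by its value $p_is^2+s$ at $v$, where $p_i=h_i'(v)$. We now work in $\kappa(v)$. Shift $s$ so that $x=\sqrt{a_4}+s^2$. Comparing \eqref{eq:der} with $y^2=x^3+a_4x+a_6$ gives
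\[F_i(s):=p_is^4+s^3+p_0s^2=a_6'+\sqrt{a_6}+a_4'\sqrt{a_4},\qquad p_0=a_4'+a_4^{1/4}.\]
The right side is uniform in $\kappa(v)$. Count each $\eta$ with multiplicity the number of solutions $s$ that give it. This can only increase the right side of \eqref{eq:ss}. With this convention,
\[\E_{a_6}\Theta_v(\bt)=\pm q_v^{-1}\sum_{F_1(s_1)=F_2(s_2)}(-1)^{\Tr(\gamma_1s_1+\gamma_2s_2)},\qquad\gamma_i^2=\beta_i'(\beta_i'+p_i).\]
Since $P(v)\ne0$, the quartic curve $F_1=F_2$ has a single point at infinity, and is smooth there. So it is geometrically irreducible. With $t=s_2/s_1$, its equation becomes
\[(p_1+p_2t^4)s_1^2+(1+t^3)s_1+p_0(1+t^2)=0.\]
The trace of $\gamma_1s_1+\gamma_2s_2$ to the $t$-line is $(\gamma_1+\gamma_2t)(1+t^3)/(p_1+p_2t^4)$. Let $t_0^4=p_1/p_2$. The pole at $t_0$ has order at most $4$, and its coefficient of order $-3$ is $(\gamma_2+\gamma_1t_0^2)/p_2$. This is nonzero because $P'(v)\ne0$. So $\gamma_1s_1+\gamma_2s_2$ is not geometrically of the form $\wp(f)$. Weil's bound gives $\E_{a_6}\Theta_v(\bt)=O(q_v^{-1/2})$, which proves the claim.

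\subsection{Proof of Proposition \ref{prop:ss}}
The first term of \eqref{eq:ss} has average $\lesssim1$.

Each of $\dd h_i$ and $\dd\beta_i$ is uniform in a set of size $q^d$. The tuples with $P\ne0$ and $P'=0$ have proportion $\lesssim q^{-2d}$. Indeed, if both summands of $P'$ vanish, then $\dd\beta_i\in\{0,\dd h_i\}$. If not, the second summand leaves $\lesssim1$ choices for $\dd h_1$ and $\dd\beta_1$, since both divide it. So these tuples contribute $\lesssim\E\prod\iota_v^2\lesssim1$.

Finally, fix a tuple with $PP'\ne0$. By the local estimates,
\[\E_{c,a_4,a_6}\prod_{v\mid c}\Theta_v(\bt)\lesssim q^{3d/2}\,\E_c\prod_{v\mid c,\ v\nmid PP'}q_v^{-1}\lesssim q^{-3d/2}.\]
Multiplying by $q^{2d}$ completes the proof.\qed

\section{\bf Proof of the Main Results}\label{s:proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:parity}]
By \eqref{eq:weights} and summation over heights, it suffices to prove that
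\[\E_{W\in\WW}\one_{\min}\big((\#\Sel_2)^r-C_r\big)\quad(r=1,2),\qquad\E_{W\in\WW}\one_{\min}(-1)^{\dim\Sel_2}(\#\Sel_2)^r\quad(r=0,1)\]
are $O(q^{-\delta d})$. Take $\eps$ small and $\theta=\eps^4$. By Proposition \ref{prop:ss}, the equations with $a=0$ contribute $\lesssim q^{-d/2}$. By Proposition \ref{prop:tail}, those with $a\neq0$ and $\deg\bb>\theta d$ contribute $\lesssim q^{-\theta d/16}$.

For the other equations, Lemma \ref{lem:mainterm} lets us replace $C_r$ by $I_r$. It remains to sum \eqref{eq:error} over the $O(q^{\theta d})$ values of $\bb$. For $r=1$, Lemma \ref{lem:T} gives $q^{-d+O(\theta d)}$. For $r=2$, it bounds the terms with $\omega=0$ by $q^{-d/2+O(\theta d)}$, and Proposition \ref{prop:twist} bounds the rest by $q^{-\eps^3d/2+O(\theta d)}$.

For the signed averages, use the parity formula of Lemma \ref{lem:iso}. Outside $S$ we have $\iota_v=2$ at the zeros of $\Delta$, and $\iota_v=1$ elsewhere. So for fixed $a$ and $\bb$, the signed average is $\pm q^{rd}\sum_\omega\E_\bt T_\omega^-(\bt)$. For $r\le1$ this is $\ll q^{-d+O(\theta d)}$, by Lemma \ref{lem:T}.

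Both theorems follow, with $\delta=\eps^4/17$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Write $X=\#\Sel_2$, and work up to $o(1)$. By the two theorems, each parity class has mass $1/2$ and contributes $3/2$ to $\Av_d(X)$. On the even class, $3\cdot\one_{X=1}\ge4-X$. On the odd class, $6\cdot\one_{X=2}\ge8-X$. These give the bounds $1/6$ and $5/12$.

Next, $X^2\ge5X-4$ on the even class and $X^2\ge10X-16$ on the odd class. So they contribute at least $11/2$ and $7$ to $\Av_d(X^2)=15$, and hence at most $8$ and $19/2$. Finally,
\[36\cdot\one_{X=4}\ge(X-1)(16-X)\quad\text{and}\quad144\cdot\one_{X=8}\ge(X-2)(32-X)\]
on the even and odd classes, respectively. Each right side contributes at least $19/2$. This gives $19/72$ and $19/288$.
\end{proof}

\end{document}
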